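\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\def \P {\mathbb{P}}
\def \Gm {\mathbb{G}_m}
\def \Z {\mathbb{Z}}
\def \Q {\mathbb{Q}}
\def \R {\mathbb{R}}
\def \D {\mathbb{D}}
\def \O {\mathcal{O}}
\def \cA {\mathcal{A}}
\def \cE {\mathcal{E}}
\def \cU {\mathcal{U}}

\begin{document}
\title{On the non-archimedean Brody theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the analogue of Brody's theorem fails in non-archimedean analysis. Let $K$ be a complete algebraically closed field whose residue field has characteristic $p>2$ and transcendence degree at least $6$ over $\mathbb{F}_p$. We construct a smooth projective variety over $K$ which contains no entire curve, but on which the Cherry--Kobayashi semi-distance is not a distance and for which the analytic maps from the unit disc do not form a normal family. This disproves the Brody part of a conjecture of Cherry, in the form stated by Rodr\'iguez V\'azquez.
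\end{abstract}

\maketitle

\section{Introduction}

A complex manifold can be called hyperbolic in two senses. One may ask that it contain no nonconstant entire curve, or one may ask, following Kobayashi, that the holomorphic discs in it define a genuine distance. The second condition easily implies the first. For compact manifolds the converse is a basic result of the subject, and it allows Nevanlinna theory to be used to prove statements about discs.

\begin{theorem}[Brody \cite{Bro}]
A compact complex manifold $X$ is Kobayashi hyperbolic if and only if every holomorphic map $\mathbb{C}\to X$ is constant.
\end{theorem}

Now let $K$ be an algebraically closed field, complete for a nontrivial non-archimedean absolute value. Cherry \cite{Ch96} defined an analogue $d_X$ of the Kobayashi semi-distance on an analytic space $X$ over $K$ (the definitions are recalled in Section~\ref{snot}). His conjecture \cite{Ch94,Ch96} on its behavior was put in the following form by Rodr\'iguez V\'azquez.

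\begin{conjecture}[{\cite[Conjecture 1]{RV}}]
\label{conj}
For a smooth compact boundaryless analytic space $X$ over $K$, the following are equivalent:
\begin{enumerate}
\item $d_X$ is a distance;
\item $X$ contains no entire curve;
\item $X$ contains no rational curve;
\item the analytic maps from the open unit disc to $X$ form a normal family.
\end{enumerate}
\end{conjecture}

Cherry \cite{Ch93,Ch94,Ch96} proved the equivalence of (1), (2), and (3) for curves, abelian varieties, and several classes of surfaces. In residue characteristic zero, Rodr\'iguez V\'azquez \cite{RV} proved the full conjecture for projective curves. She also established a rescaling lemma of Zalcman type, which produces larger and larger discs, and pointed out that these are not known to converge to an entire curve.

Our concern is the analogue of Brody's theorem, that is, the implications from (2) to (1) and to (4). We show that both are false.

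\begin{theorem}
\label{tmain2}
Suppose that the residue field of $K$ has characteristic $p>2$ and transcendence degree at least $6$ over $\mathbb{F}_p$. Then there is a smooth projective variety $Y$ over $K$, with ample canonical bundle, which has the following properties.
\begin{enumerate}
\item[(a)] Every analytic map $\Gm\to Y$ is constant. In particular, $Y$ contains no entire curve.
\item[(b)] There are distinct points $P_0,P_1\in Y(K)$ such that, for every $r>1$, some analytic map $f:\{|z|<r\}\to Y$ satisfies $f(0)=P_0$ and $f(1)=P_1$. In particular, $d_Y(P_0,P_1)=0$.
\item[(c)] The analytic maps from the open unit disc to $Y$ do not form a normal family.
\end{enumerate}
\end{theorem}

The field $K$ itself may have characteristic $0$ or $p$. The hypothesis on the transcendence degree is used only to supply an abelian variety over the residue field whose Kummer variety has no rational curves; see Theorem \ref{tmain} for the general statement.

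The variety $Y$ is built around the Kummer variety of an abelian variety $A$ with good reduction. The reduction of $A$ contains an elliptic curve which does not lift. If the inclusion of this curve is multiplied by $p^N$, it lifts to an order that grows with $N$, as in Drinfeld's rigidity lemma \cite[\S 1.1]{Katz}. This is the source of the large discs.

Our argument excluding entire curves resembles a step in Levin's refinement \cite{Lev} of the non-archimedean Second Main Theorems of Ru \cite{Ru} and An \cite{An}. Levin treats the smallest of several proximity functions as the proximity to the intersection of the corresponding hypersurfaces, and obtains his improvement from the precise scheme structure of that intersection. We work on an integral model, intersecting a locally defined horizontal hypersurface with a multiple of the special fiber. The local hypersurfaces do not glue, but the intersections do, and they form a maximal infinitesimal lift of the elliptic curve. Along an entire curve the proximity to this subscheme turns out to be constant, and this contradicts maximality. The order of the maximal lift plays the part of the type in Ueda's theory \cite{Ueda} of complex curves with flat normal bundle.

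Theorem \ref{tmain2} does not cover residue characteristic $0$ or $2$, nor the field $\mathbb{C}_p$. By Theorem \ref{tmain}, a positive answer to the following question would extend it to $\mathbb{C}_p$ for $p>2$.

\begin{question}
Is there an ordinary principally polarized abelian variety $B\neq 0$ over $\overline{\mathbb{F}}_p$ such that $B/\{\pm1\}$ contains no rational curve?
\end{question}

\section{Notation and definitions}
\label{snot}

We denote the residue field of $K$ by $k$, and assume from now on that $k$ has characteristic $p>2$. We fix a complete discrete valuation ring $R\subset K$ with residue field $k$ and uniformizer $\varpi$, where $\varpi=p$ if $K$ has characteristic $0$. To obtain $R$, start from $\Q_p$ or $\mathbb{F}_p((\varpi))$, adjoin lifts of a transcendence basis of $k$ together with compatible systems of their $p$-power roots, and complete the maximal unramified extension.

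Analytic spaces are taken in the sense of Berkovich \cite{Ber}, and a variety over $K$ is denoted by the same letter as its analytification. An entire curve is a nonconstant analytic map from $\mathbb{A}^1$. Let $\D$ be the open unit disc. For $P,Q\in X(K)$, one sets
\begin{equation*}
d_X(P,Q)=\inf\sum_{i=1}^n|z_i-w_i|,
\end{equation*}
the infimum being over analytic maps $f_1,\ldots,f_n:\D\to X$ and points $z_i,w_i\in\D(K)$ with $f_1(z_1)=P$, $f_i(w_i)=f_{i+1}(z_{i+1})$, and $f_n(w_n)=Q$. Our results are unchanged if the closed disc is used instead. A family of analytic maps $\D\to X$ is normal if each point of $\D$ has a neighborhood on which every sequence in the family has a subsequence converging pointwise to a continuous map \cite{FKT,RV}.

If $\mathcal{X}$ is a projective $R$-scheme, there is a reduction map from the analytic space $\mathcal{X}_K$ to the scheme $\mathcal{X}_k$. The inverse image of a closed subset is open, and is called its tube. If $\mathcal{X}$ is smooth, the tube of a closed point is an open polydisc.

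By a \emph{finite cover of $\Gm$} we mean a smooth connected analytic curve $H$ with a finite surjective map $z:H\to\Gm$. Such a curve is noncompact and has no boundary. We use two standard facts about smooth curves without boundary (see \cite{Ber,BPR,Thu}).

The first is the \emph{maximum principle}: if $F$ is analytic and $|F|$ has a local maximum at $\xi$, then $|F|$ is constant near $\xi$.

The second is the \emph{slope formula}. At a point $\eta$ of type $2$, the residue field of $\mathcal{H}(\eta)$ is the function field of a smooth projective curve $C$ over $k$. The branches at $\eta$ correspond bijectively, and functorially, to the closed points of $C$. If $|F(\eta)|=1$, then the outgoing slope of $-\log|F|$ along the branch $v$ is the order at $v$ of the reduction of $F$.

Finally, let $\cE$ be an elliptic curve over $R$, let $E=\cE_K$, and let $M$ be a line bundle on $\cE$ with a trivialization on $\cE_k$. We let $\Delta(M)\to E$ be the open subset of the total space of $M_K$ consisting of the points that reduce to the section $1$. In a local frame of $M$ lifting the trivialization, it is given by $|s-1|<1$, where $s$ is the fiber coordinate. The formation of $\Delta(M)$ commutes with pullback. Two trivializations differ by an element of $k^*$, so $\Delta(M)$ is independent of the trivialization up to isomorphism over $E$.

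\section{A Liouville theorem}
\label{sliou}

We begin with a form of Liouville's theorem for functions that are only locally absolute values of analytic functions.

\begin{lemma}
\label{lliou}
Let $H$ be a finite cover of $\Gm$, let $\delta>0$, and let $\theta:H\to[\delta,\infty)$ be continuous and bounded. Suppose that, near every point where $\theta>\delta$, the function $\theta$ is the absolute value of an analytic function. Then $\theta$ is constant. In particular, bounded analytic functions on $H$ are constant.
\end{lemma}

\begin{proof}
Let $c$ be the maximum of $\theta$ on the compact set $\{|z|=1\}$, and suppose that $\theta(\xi)>c$ for some $\xi$. Replacing $z$ by $1/z$ if necessary, we have $|z(\xi)|>1$. For a large integer $n$, the function $\theta^n/|z|$ exceeds $c^n$ at $\xi$, and it tends to $0$ as $|z|\to\infty$. Its maximum over $\{|z|\geq 1\}$ is therefore attained on a nonempty compact set, on which $|z|>1$ and $\theta>c\geq\delta$. By the maximum principle this set is also open in $H$. That is impossible, as $H$ is connected and noncompact.

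Hence $\theta\leq c$ everywhere. If $c=\delta$ we are done. If $c>\delta$, the maximum principle shows that $\{\theta=c\}$ is open as well as closed, so it is all of $H$. For the last assertion, take $\theta=\max(|F-F(\xi)|,\delta)$ with $\xi\in H(K)$, and let $\delta\to0$.
\end{proof}

The next theorem is the main step in excluding entire curves.

\begin{theorem}
\label{tliou}
Let $\cE$ be an elliptic curve over $R$ with ordinary reduction. Let $M$ be a line bundle on $\cE$ which is trivial on $\cE_k$ and has infinite order. Let $H$ be a finite cover of $\Gm$. If an analytic map $\psi:H\to E$ lifts to $\Delta(M)$, then $\psi$ is constant.
\end{theorem}

\begin{proof}
Suppose that $\psi$ is nonconstant, and let $s$ be the section of $\psi^*M$ given by the lift. Let $\xi_E\in E$ be the point that reduces to the generic point of $\cE_k$. Its complement is a disjoint union of open discs, so by Lemma \ref{lliou} there is a point $\eta\in H$ with $\psi(\eta)=\xi_E$. This point has type $2$. Let $C$ be its residue curve and $\bar\psi:C\to\cE_k$ the induced nonconstant map.

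We first reduce to the case where
\begin{equation}
\label{einj}
\bar\psi^*:H^1(\cE_k,\O)\to H^1(C,\O)\quad\text{is injective.}
\end{equation}
Factor $\bar\psi$ as $C\to\cE'_k\to\cE_k$, where the second map is an \'etale isogeny of the largest possible degree. The curve $\cE_k'$ is ordinary, so $H^1(\cE'_k,\O)$ is spanned by the class of a connected \'etale $\Z/p\Z$-cover. By maximality this cover does not split over $C$. Since $H^1_{\text{\'et}}(C,\Z/p\Z)$ injects into $H^1(C,\O)$, the map $H^1(\cE'_k,\O)\to H^1(C,\O)$ is injective.

The isogeny lifts to an \'etale isogeny $\cE'\to\cE$ over $R$. The pullback of $M$ to $\cE'$ has infinite order, because its norm is a positive power of $M$. The extension $\mathcal{H}(\xi_{E'})/\mathcal{H}(\xi_E)$ is unramified, so the inclusion $k(\cE'_k)\subset k(C)$ lifts by Hensel's lemma to an embedding $\mathcal{H}(\xi_{E'})\to\mathcal{H}(\eta)$. This defines a point $\eta'$ of $H\times_EE'$ with residue curve $C$. The connected component containing $\eta'$ is again a finite cover of $\Gm$. Replacing $H$ by this component and $\cE$ by $\cE'$, we may assume \eqref{einj}.

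As $M$ is nontrivial, there is a largest integer $m\geq1$ such that $M$ is trivial modulo $\varpi^m$. Choose a trivialization modulo $\varpi^m$ extending the given one on $\cE_k$, and lift it to frames of $M$ on two affine open sets $\cU_0,\cU_1$ covering $\cE$. The transition function has the form
\begin{equation*}
G=1+\varpi^mh,\qquad h\in\O(\cU_0\cap\cU_1).
\end{equation*}
The reduction $\bar h$ represents a nonzero class in $H^1(\cE_k,\O)$, since otherwise $M$ would be trivial modulo $\varpi^{m+1}$.

For $a=0,1$, let $s_a$ be the coordinate of $s$ in the frame on $\cU_a$. It is analytic on the open set $\psi^{-1}(\cU_{a,K})$, and
\begin{equation}
\label{etrans}
s_0-1=(G\circ\psi)(s_1-1)+\varpi^m\,h\circ\psi.
\end{equation}
Let $H_a\subset\psi^{-1}(\cU_{a,K})$ be the set of points whose image reduces into $\cU_{a,k}$. The sets $H_0$ and $H_1$ are closed and cover $H$, and $|s_a-1|<1$ on $H_a$. Put $\delta=|\varpi|^m$ and
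\begin{equation*}
\theta=\max(|s_a-1|,\delta)\quad\text{on }H_a.
\end{equation*}
By \eqref{etrans} the two definitions agree on $H_0\cap H_1$, so $\theta$ is a continuous function on $H$ with $\delta\leq\theta<1$. The function $-\log\theta$ is the proximity to the subscheme $\{s_a=1\}\cap\{\varpi^m=0\}$ referred to in the Introduction.

We check the remaining hypothesis of Lemma \ref{lliou}. Let $\theta(\xi)>\delta$. If $\xi$ lies in just one of the sets $H_a$, then so does a neighborhood of $\xi$, and $\theta=|s_a-1|$ near $\xi$. If $\xi$ lies in both, then the strict inequalities
\begin{equation*}
\max(|\varpi^mh\circ\psi|,\delta)<|s_1-1|<1
\end{equation*}
hold at $\xi$, hence near $\xi$. There $\theta=|s_0-1|=|s_1-1|$ by \eqref{etrans}.

Dividing $s$ by a constant congruent to $1$, we can arrange that $s_a=1$ at some $K$-point of $H_a$, for one value of $a$. Lemma \ref{lliou} now shows that $\theta=\delta$ everywhere. In other words, the functions $F_a=(s_a-1)/\varpi^m$ satisfy $|F_a|\leq1$ on $H_a$.

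Let $\sigma_a\in k(C)$ be the reduction of $F_a$ at $\eta$. Let $v$ be a closed point of $C$ with $\bar\psi(v)\in\cU_{a,k}$. The branch $v$ is mapped by $\psi$ into the tube of $\bar\psi(v)$, so $|F_a|\leq1$ along this branch. By the slope formula, $\sigma_a$ has no pole at $v$. Thus $\sigma_a$ is regular on $\bar\psi^{-1}(\cU_{a,k})$. Dividing \eqref{etrans} by $\varpi^m$ and reducing at $\eta$, we obtain
\begin{equation*}
\sigma_0-\sigma_1=\bar h\circ\bar\psi.
\end{equation*}
So $\bar\psi^*$ kills the class of $\bar h$, contrary to \eqref{einj}.
\end{proof}

\section{A counterexample}
\label{scounter}

We can now prove the general form of our result.

\begin{theorem}
\label{tmain}
Suppose that there is an ordinary principally polarized abelian variety $B_0$ over $k$, of dimension $g\geq1$, such that $B_0/\{\pm1\}$ contains no rational curve. Then there is an abelian variety $A$ over $K$, of dimension $g+1$ and with good reduction, whose Kummer variety $X=A/\{\pm1\}$ has properties {\rm (a)}, {\rm (b)}, and {\rm (c)} of Theorem {\rm \ref{tmain2}}. Moreover, $X$ is contained in a smooth projective variety with ample canonical bundle and the same three properties.
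\end{theorem}

We define $A$ by means of Serre--Tate theory, in the following form \cite[Theorem 2.1]{Katz}. For an ordinary abelian variety $A_0$ over $k$, write $A_0^t$ for the dual and $T_pA_0=\varprojlim A_0[p^n](k)$. The liftings of $A_0$ to $R/\varpi^n$ correspond bijectively to the $\Z_p$-bilinear forms
\begin{equation*}
q:T_pA_0\times T_pA_0^t\to 1+\varpi R/\varpi^nR,
\end{equation*}
and the formal group of each lifting is a power of $\widehat{\mathbb{G}}_m$. Given liftings of $A_0$ and $A_0'$ with forms $q$ and $q'$, a homomorphism $u:A_0\to A_0'$ lifts, necessarily uniquely, if and only if
\begin{equation}
\label{eST}
q(\alpha,u^t\beta)=q'(u\alpha,\beta)\quad\text{for all }\alpha,\beta.
\end{equation}
If $A_0^t$ is identified with $A_0$ by a principal polarization, then the polarization lifts if and only if $q$ is symmetric.

Let $E_0$ be an ordinary elliptic curve over $k$, and let $\cE$ be its lifting to $R$ with trivial form. Give $A_0=E_0\times B_0$ the product polarization. Choose a generator $e_0$ of $T_pE_0$ and a basis $e_1,\ldots,e_g$ of $T_pB_0$. Let $\gamma=1+\varpi$, which is not a root of unity, and set
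\begin{equation*}
q(e_0,e_1)=q(e_1,e_0)=\gamma,\qquad q(e_i,e_j)=1\quad\text{for all other }(i,j).
\end{equation*}
This form is symmetric. The corresponding formal lifting is therefore polarized, and comes from a projective abelian scheme $\cA$ over $R$. We let $A=\cA_K$, and we let $T\subset A$ be the tube of $E_0\times\{0\}$. It is an open subgroup of $A$.

\begin{lemma}
\label{ltube}
There is a homomorphism $\pi:T\to E$ whose kernel is isomorphic to the multiplicative group $\{|s-1|<1\}^g$, and an isomorphism over $E$
\begin{equation*}
T\cong\Delta(M_1)\times_E\cdots\times_E\Delta(M_g).
\end{equation*}
Here $M_1,\ldots,M_g$ are line bundles on $\cE$ which are trivial on $E_0$, and at least one of them has infinite order.
\end{lemma}

\begin{proof}
Let $q'$ be the form with $q'(e_0,e_1)=\gamma$ and $q'(e_i,e_j)=1$ otherwise, and let $\cA'$ be the corresponding formal abelian scheme. We claim that the completions of $\cA$ and $\cA'$ along $E_0\times\{0\}$ are isomorphic as formal group schemes.

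Let $u_N:E_0\times B_0^{(p^N)}\to A_0$ be the product of the identity and the $N$-fold Verschiebung. This isogeny is \'etale. On Tate modules, $u_N^t$ is bijective and $u_N$ has image $\Z_pe_0\oplus p^NT_pB_0$. By \eqref{eST}, it lifts to \'etale isogenies $\cA_N\to\cA$ and $\cA_N'\to\cA'$, where the forms of $\cA_N$ and $\cA'_N$ send $(\alpha,u_N^t\beta)$ to $q(u_N\alpha,\beta)$ and $q'(u_N\alpha,\beta)$, respectively. Being \'etale, these isogenies induce isomorphisms on the completions along $E_0\times\{0\}$.

Given $n$, we have $\gamma^{p^N}\equiv1\pmod{\varpi^n}$ for large $N$. The two forms then agree modulo $\varpi^n$, so $\cA_N$ and $\cA'_N$ are isomorphic liftings over $R/\varpi^n$. This identifies the two completions modulo $\varpi^n$. Since lifts of homomorphisms are unique, the identification is independent of $N$ and compatible as $n$ varies. The claim follows. As $T$ is the analytic generic fiber of the completion, we may compute it on $\cA'$.

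Since $q'(\alpha,e_0)=1$ for all $\alpha$, the projection $A_0\to E_0$ lifts to a homomorphism $\cA'\to\cE$. This homomorphism is smooth, and its kernel is a lifting of $B_0$, with formal group $\widehat{\mathbb{G}}_m^g$. By smoothness, the section $E_0\times\{0\}$ lifts over each affine open subset. The completion of $\cA'$ is thus a $\widehat{\mathbb{G}}_m^g$-torsor over $\cE$, with transition functions congruent to $1$ modulo $\varpi$. Their $g$ components define formal line bundles $M_1,\ldots,M_g$, which are algebraic because $\cE$ is projective. This gives $\pi$ and the isomorphism.

Suppose that $M_j^{\otimes n}$ is trivial for all $j$, where $n\geq1$. The $M_j$ have degree zero, so $[n]^*M_j\cong M_j^{\otimes n}$, and the pullback of the torsor by $[n]$ is trivial. Hence $(n,0):E_0\to A_0$ lifts to a morphism $\cE\to\cA'$, which becomes a homomorphism after a translation. Then \eqref{eST} gives $1=q'(ne_0,e_1)=\gamma^n$, a contradiction.
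\end{proof}

To pass from $X$ to a smooth variety we use a Bertini argument, similar to those of Kleiman and Altman \cite{KA}.

\begin{lemma}
\label{lembed}
Let $X\subset\P^N$ be a projective variety, and let $Z$ be an abelian variety of dimension $n=N+\dim X$. There is a smooth projective variety $Y\subset\P^N\times Z$, with ample canonical bundle, such that the fiber of $Y\to Z$ over $0$ is the union of $X$ and a finite set, and all other fibers are finite.
\end{lemma}

\begin{proof}
Let $L$ be very ample on $Z$, and let $V$ be the space of sections of $\O(d)\boxtimes L^{\otimes d}$ that vanish on $X\times\{0\}$. Take $d\geq\max(n,3)$ so large that $V$ generates $1$-jets at each point outside $X\times\{0\}$. Let $Y$ be the zero scheme of $N$ general elements of $V$. Away from $X\times\{0\}$, Bertini's theorem shows that $Y$ is smooth of dimension $n$ and meets $\P^N\times\{0\}$ in a finite set.

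The space $V$ contains the products of forms of degree $d$ with sections of $L^{\otimes d}$ vanishing at $0$. So at a point of $X\times\{0\}$, the derivatives of our $N$ sections in the directions of $Z$ can form an arbitrary $N\times n$ matrix. The matrices of rank less than $N$ have codimension $n-N+1>\dim X$. Therefore $Y$ is smooth of dimension $n$ along $X\times\{0\}$ as well.

For $b\neq0$, the restriction of $V$ to $\P^N\times\{b\}$ consists of all forms of degree $d$. Vanishing on a given irreducible subvariety of positive dimension imposes at least $d+1$ conditions on such a form. Choosing the forms one at a time, we see that the $N$-tuples with infinitely many common zeros have codimension at least $d+1>\dim Z$. Hence a general $Y$ has finite fiber over every $b\neq0$.

Finally, $Y$ is connected, being a complete intersection of ample divisors of positive dimension. Its canonical bundle is the restriction of the ample bundle $\O(Nd-N-1)\boxtimes L^{\otimes Nd}$.
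\end{proof}

\begin{proof}[Proof of Theorem \ref{tmain}]
Since $p$ is odd, the model $\cA/\{\pm1\}$ of $X$ has special fiber $A_0/\{\pm1\}$.

We first prove (a), starting with a reduction argument that goes back to Cherry \cite{Ch94}. Let $f:\Gm\to X$ be analytic. Compose $f$ with the reduction map and with the projection $A_0/\{\pm1\}\to B_0/\{\pm1\}$. For each $\xi\in\Gm$, the residue field of $\mathcal{H}(\xi)$ is either $k$ or a rational function field in one variable over $k$. As $B_0/\{\pm1\}$ contains no rational curve, the image of $\xi$ is a closed point. The fibers of the composite map are therefore open, and so the map is constant, say with value the class of $b\in B_0(k)$.

Let $H$ be the normalization of an irreducible component of $\Gm\times_XA$ that surjects onto $\Gm$. Then $H$ is a finite cover of $\Gm$, and $f$ lifts to a map $\phi:H\to A$. The image of $\phi$ lies in the tube of $E_0\times\{b,-b\}$. Since $H$ is connected, a translate $\phi'$ of $\phi$ has image in $T$. By Lemma \ref{ltube} and Theorem \ref{tliou}, $\pi\circ\phi'$ is constant. The fibers of $\pi$ are open polydiscs, so $\phi'$ is constant by Lemma \ref{lliou}. Hence $f$ is constant.

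We turn to (b). Write $\cE$ in Legendre form $y^2=x(x-1)(x-\lambda)$, and let $t=x/y$. Then $t$ is a coordinate on the tube of the origin, which is the set where $|x|>1$, and $|x|=|t|^{-2}$ there. We have $M_j\cong\O((a_j)-(0))$ for points $a_j\in\cE(R)$ that reduce to $0$ and are not all torsion. Put
\begin{equation*}
\epsilon_N=\max_j|t(p^Na_j)|,\qquad W_N=\{w\in E\mid |x(w)|<\epsilon_N^{-2}\}.
\end{equation*}
Then $0<\epsilon_N<1$, and $\epsilon_N\to0$ as $N\to\infty$.

Consider the rational section $1$ of the line bundle
\begin{equation*}
\O((p^Na_j)-(0))\cong[p^N]^*M_j.
\end{equation*}
Outside the tube of the origin it is a frame that lifts the trivialization on $E_0$. On the tube of the origin such a frame is $t/(t-t(p^Na_j))$, and the coordinate of our section is $1-t(p^Na_j)/t$. This is congruent to $1$ where $|t|>\epsilon_N$. So over $W_N$ the section takes values in $\Delta([p^N]^*M_j)$. By Lemma \ref{ltube}, these $g$ sections give an analytic map $\phi_N:W_N\to T$ with $\pi\circ\phi_N=[p^N]$.

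The sum $\phi_N(w)+\phi_N(-w)$ lies in $\ker\pi$, on which multiplication by $2$ is an analytic automorphism. We may therefore define
\begin{equation*}
\Phi_N(w)=\phi_N(w)-\tfrac12\bigl(\phi_N(w)+\phi_N(-w)\bigr).
\end{equation*}
Then $\pi\circ\Phi_N=[p^N]$ and $\Phi_N(-w)=-\Phi_N(w)$. Passing to the quotients by $\pm1$, we get an analytic map
\begin{equation*}
f_N:\{|x|<\epsilon_N^{-2}\}\to X.
\end{equation*}
For $i=0,1$, the point $(x,y)=(i,0)$ of $E$ has order $2$, and so is fixed by $[p^N]$. Its image under $\Phi_N$ is a $2$-torsion point of $T$ lying above $(i,0)$. There is only one such point $\tau_i$, as $\ker\pi$ has no $2$-torsion. Thus $f_N(0)$ and $f_N(1)$ are the classes $P_0$ and $P_1$ of $\tau_0$ and $\tau_1$. These are distinct and independent of $N$. Since $\epsilon_N\to0$, this proves (b).

For (c), choose $c_N\in K$ with $|c_N|=\epsilon_N$, and define $h_N:\D\to X$ by $h_N(z)=f_N(z/c_N)$. Let $\Omega\subset X$ be the tube of the class of the origin. If $z\in\D(K)$ is nonzero, then $|z/c_N|>1$ for large $N$. The points of $E$ above $z/c_N$ then reduce to $0$, and so $h_N(z)\in\Omega$. On the other hand, $h_N(0)=P_0$ for all $N$. The point $P_0$ lies in the tube of a different closed point, and hence outside the closure of $\Omega$. So no subsequence of $(h_N)$ converges pointwise near $0$ to a map that is continuous at $0$.

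Finally, apply Lemma \ref{lembed} with $Z$ a power of $E$. The resulting variety $Y$ contains $X$ as a closed subvariety, so it inherits (b) and (c). Since $Z$ has good reduction and its reduction contains no rational curve, the argument at the start of the proof shows that an analytic map $\Gm\to Z$ has image in the tube of a closed point, and is therefore constant. An analytic map $\Gm\to Y$ thus has image in one fiber of $Y\to Z$. It then maps to a point or into $X$, and in both cases it is constant.
\end{proof}

It remains to find $B_0$. Pirola \cite{Pir} proved that the Kummer variety of a very general complex abelian variety of dimension at least $3$ contains no rational curve, and Oort and de Jong \cite{OJ} treated positive characteristic. We give a short tropical proof of the statement that we need. Together with Theorem \ref{tmain}, it completes the proof of Theorem \ref{tmain2}.

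\begin{theorem}
\label{tkummer}
If $k$ has transcendence degree at least $6$ over $\mathbb{F}_p$, then there is an ordinary principally polarized abelian threefold $B_0$ over $k$ such that $B_0/\{\pm1\}$ contains no rational curve.
\end{theorem}

\begin{proof}
The moduli space of principally polarized abelian threefolds has dimension $6$, and both required properties are invariant under extension of algebraically closed fields. So it is enough to find an example over one algebraically closed field of characteristic $p$. We use the field $L$ of Hahn series in a variable $u$, with real exponents and coefficients in $\overline{\mathbb{F}}_p$.

Let $\Theta$ be a positive definite symmetric real $3\times3$ matrix whose entries $\Theta_{ij}$, $i\leq j$, are linearly independent over $\Q$. Let $B$ be the quotient of $\Gm^3$ by the group generated by the columns of $(u^{\Theta_{ij}})$. This is a principally polarized abelian variety \cite[Chapter 6]{FvdP}. It is ordinary, since $B[p](L)\cong(\Z/p\Z)^3$. The valuation defines a map $\nu:B\to\R^3/\Theta\Z^3$ with affinoid fibers.

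Call a point of $\frac12\Theta\Z^3$ a \emph{center}, and call a line in $\R^3$ \emph{special} if it has rational direction and contains a center. By the choice of $\Theta$, we have $w^{\mathsf T}\Theta v\neq0$ for all nonzero $v,w\in\Q^3$. So the difference of two distinct centers never lies in the real span of two rational vectors. It follows that a special line contains exactly one center, and that two special lines which meet have the same center. In particular, a point that is not a center lies on at most one special line.

Suppose that $B/\{\pm1\}$ contains a rational curve. Then there are a smooth connected projective curve $C$, an involution $\iota$ with $C/\iota\cong\P^1$, and a nonconstant map $\phi:C\to B$ with $\phi\circ\iota=-\phi$. Let $\Gamma$ be an $\iota$-stable skeleton of $C$, subdivided so that $\iota$ reverses no edge. The quotient $\Gamma/\iota$ embeds in the analytic projective line, so it is a tree, and we choose a root for it. The map $\nu\circ\phi$ is given locally by the valuations of invertible functions. Hence it factors through the retraction onto $\Gamma$, it is affine with integral slope on each edge, and the outgoing slopes at each vertex sum to zero \cite{BPR}.

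We claim that every edge $e$ of nonzero slope is mapped, after lifting to $\R^3$, into a special line. We argue by descending induction on the distance from the root to the image of $e$ in $\Gamma/\iota$. Let $v$ be the endpoint of $e$ that is farther from the root, and let $\tilde v\in\R^3$ be a lift of $\nu(\phi(v))$. The claim is clear if $\tilde v$ is a center, which is the case if $\iota v=v$. Otherwise, the edges at $v$ map bijectively to the edges at its image in the tree, so all of them except $e$ are farther from the root than $e$. At least one of these has nonzero slope, because the slopes sum to zero. By induction, all those of nonzero slope lie along the unique special line through $\tilde v$. Using the sum of the slopes again, so does $e$.

Now lift $\nu\circ\phi$ to a map from the universal cover of $\Gamma$ to $\R^3$, and suppose that this map is nonconstant. Its image is a union of segments of special lines, any two of which are joined by a finite chain of such segments. So all these lines have the same center. The fundamental group of $\Gamma$ acts on the image by translations, which must fix this center and are therefore trivial. We obtain a nonconstant harmonic map from the finite graph $\Gamma$ to $\R^3$, which is impossible.

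Hence $\nu\circ\phi$ is constant. Then $\phi$ maps the projective curve $C$ into an affinoid space, and so $\phi$ is constant, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An}
T.~T.~H. An, \emph{A defect relation for non-Archimedean analytic curves in arbitrary projective varieties}, Proc. Amer. Math. Soc. \textbf{135} (2007), 1255--1261.

\bibitem{BPR}
M.~Baker, S.~Payne, and J.~Rabinoff, \emph{On the structure of non-Archimedean analytic curves}, Tropical and non-Archimedean geometry, Contemp. Math., vol. 605, Amer. Math. Soc., 2013, pp.~93--121.

\bibitem{Ber}
V.~G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr., vol.~33, Amer. Math. Soc., 1990.

\bibitem{Bro}
R.~Brody, \emph{Compact manifolds and hyperbolicity}, Trans. Amer. Math. Soc. \textbf{235} (1978), 213--219.

\bibitem{Ch93}
W.~Cherry, \emph{Hyperbolic $p$-adic analytic spaces}, Ph.D. thesis, Yale University, 1993.

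\bibitem{Ch94}
W.~Cherry, \emph{Non-Archimedean analytic curves in abelian varieties}, Math. Ann. \textbf{300} (1994), 393--404.

\bibitem{Ch96}
W.~Cherry, \emph{A non-Archimedean analogue of the Kobayashi semi-distance and its non-degeneracy on abelian varieties}, Illinois J. Math. \textbf{40} (1996), 123--140.

\bibitem{FKT}
C.~Favre, J.~Kiwi, and E.~Trucco, \emph{A non-Archimedean Montel's theorem}, Compos. Math. \textbf{148} (2012), 966--990.

\bibitem{FvdP}
J.~Fresnel and M.~van der Put, \emph{Rigid analytic geometry and its applications}, Progr. Math., vol. 218, Birkh\"auser, 2004.

\bibitem{Katz}
N.~Katz, \emph{Serre--Tate local moduli}, Surfaces alg\'ebriques, Lecture Notes in Math., vol. 868, Springer, 1981, pp.~138--202.

\bibitem{KA}
S.~L. Kleiman and A.~B. Altman, \emph{Bertini theorems for hypersurface sections containing a subscheme}, Comm. Algebra \textbf{7} (1979), 775--790.

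\bibitem{Lev}
A.~Levin, \emph{On the $p$-adic Second Main Theorem}, Proc. Amer. Math. Soc. \textbf{143} (2015), 633--640.

\bibitem{OJ}
F.~Oort and J.~de Jong, \emph{Hyperelliptic curves in abelian varieties}, J. Math. Sci. \textbf{82} (1996), 3211--3219.

\bibitem{Pir}
G.~P. Pirola, \emph{Curves on generic Kummer varieties}, Duke Math. J. \textbf{59} (1989), 701--708.

\bibitem{RV}
R.~Rodr\'iguez V\'azquez, \emph{Hyperbolicity notions for varieties defined over a non-Archimedean field}, Michigan Math. J. \textbf{69} (2020); arXiv:1801.02479.

\bibitem{Ru}
M.~Ru, \emph{A note on $p$-adic Nevanlinna theory}, Proc. Amer. Math. Soc. \textbf{129} (2001), 1263--1269.

\bibitem{Thu}
A.~Thuillier, \emph{Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne. Applications \`a la th\'eorie d'Arakelov}, Ph.D. thesis, Universit\'e de Rennes 1, 2005.

\bibitem{Ueda}
T.~Ueda, \emph{On the neighborhood of a compact complex curve with topologically trivial normal bundle}, J. Math. Kyoto Univ. \textbf{22} (1982/83), 583--607.

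\end{thebibliography}
\end{document}
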